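# Hele-Shaw Flow with Surface Tension from Arbitrary Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the Hele-Shaw problem with surface tension whose initial interface is an arbitrary curvilinear polygon. The angles may take any values in $(0,2\pi)$. The solutions are smooth for $t>0$, and each corner is rounded off at the scale $t^{1/3}$ along a self-similar profile. The result holds for two fluids with any viscosities and densities, in which case the interface is embedded. It also holds for a single fluid, in the class of immersed domains.

## 1. Introduction

Two incompressible fluids in a Hele-Shaw cell occupy regions $\Omega_\pm(t)\subset\mathbb R^2$ separated by a curve $\Gamma(t)$. In each region the velocity $u$ and the reduced pressure $P$ obey Darcy's law,

$$\mu_\pm u=-\nabla P,\qquad \nabla\cdot u=0\qquad\text{in }\Omega_\pm(t).\tag{1.1}$$

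Let $\nu$ be the unit normal pointing into $\Omega_+$, $\kappa$ the curvature, and $V$ the normal velocity. On the interface,

$$P_+-P_-=\sigma\kappa+\mathsf g\,x_2,\qquad V=u\cdot\nu\qquad\text{on }\Gamma(t).\tag{1.2}$$

Here $\sigma>0$ is the surface tension, and $\mathsf g\in\mathbb R$ accounts for gravity and the density difference. The viscosities satisfy $\mu_+>0$ and $\mu_-\ge0$. The case $\mu_-=0$ is the one-phase Hele-Shaw problem. The case $\mu_->0$ is also called the Muskat problem with surface tension.

The Cauchy problem is well understood for interfaces that are slightly better than $C^1$; see [9, 10, 21]. A corner is invariant under the scaling $x\sim t^{1/3}$ of the equation, so it lies outside these theories. Without surface tension, a corner may persist or disappear depending on its angle and on the model [3, 11, 12, 18]. With surface tension, the curvature contains a Dirac mass at the corner. Asymptotic and numerical work [13, 20] indicates that the corner then recedes at once and self-similarly, whatever its angle.

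Rigorous results on this picture have been perturbative. Agrawal and Patel [2] constructed self-similar one-phase solutions from exact wedges of angle close to $\pi$. Wan and Yang [24] did the same for nearly flat cones in three dimensions. Chen, Hu and Nguyen [8] solved the two-phase problem with equal viscosities under a smallness condition on the slope. The weighted Hölder theory of [6] concerns a different regime, in which a corner has a waiting time.

In this paper we remove both the smallness of the corner and the self-similarity of the data. We show that every curvilinear polygon, for instance a square drop, is the initial value of a solution of (1.1)–(1.2) that is smooth for $t>0$. The precise statement is Theorem 3.2.

There are two difficulties. The first is to find self-similar profiles far from a straight line. The equation has no comparison principle, and a profile could degenerate by forming thin necks and small pockets. We exclude this using two facts. The dissipation of a profile equals a multiple of its length deficit, which yields an energy bound. Also, a pocket has to expand and must be fed through its mouth. This forces its pressure to be low, whereas surface tension forces the pressure in a small pocket to be high. The resulting a priori estimates give profiles by degree theory.

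The second difficulty is that nothing is known about the stability of these profiles. We show that each has at most finitely many growing modes, and we solve for these backwards in time. This allows us to glue any profile into a vertex.

Several ideas come from elsewhere. Degree theory was used for large self-similar solutions of the Navier–Stokes equations in [17]. It was combined with an energy identity for capillary water waves of small slope in [7]. A comparison between the distance to the origin and arclength appears for surface diffusion in [23]. Gluing self-similar solutions into singular data is familiar from geometric flows [14, 16, 19] and from [4]. Our treatment of pockets adapts the Pestov–Ionin theorem [1, 22].

Section 2 sets up the interface equation and Section 3 states the results. Profiles are constructed in Section 4. The linearized problem on a polygon is solved in Section 5, and the nonlinear problem in Section 6. The Appendix contains the elliptic and geometric lemmas.

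## 2. Notation and Preliminaries

After rescaling we may assume $\sigma=1$ and $\mu_++\mu_-=1$. We write $\mu=\mu_\pm$ in $\Omega_\pm$ and identify $\mathbb R^2$ with $\mathbb C$. The letter $\delta$ denotes a positive exponent that may decrease from line to line. We fix a smooth even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\chi_r(s)=\chi(s/r)$.

Curves are parametrized by arclength as $z(s)$, where $s$ runs over $\mathbb R$ or over a circle of length at least $1$. We put
$$\tau=z_s=e^{i\vartheta},\qquad \nu=i\tau,\qquad \kappa=\vartheta_s .$$
Sobolev norms on a curve, and the multiplier $|D|$, refer to the variable $s$. We write $H^\infty=\bigcap_mH^m$.

If $\mu_->0$, all curves are embedded and we set $\Sigma=\mathbb R^2$.

If $\mu_-=0$, we set $P_-=0$ and $\Sigma=\overline{\Omega_+}$, and we allow this domain to overlap itself. Precisely, $\Sigma$ is a flat surface homeomorphic to a closed disc, the exterior of a disc, or a half-plane. It comes with a proper, orientation-preserving local isometry $x:\Sigma\to\mathbb R^2$ that restricts to $z$ on $\partial\Sigma$ and is injective outside a compact set. We call $\Sigma$ the *filling* and regard it as part of the curve. In conformal coordinates, this means that the parametrization of the fluid domain is locally univalent. Areas, distances and sets such as $\{|x|<R\}$ are taken in $\Sigma$. The number of sheets over a point is its *multiplicity*.

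A curve is *$K$-regular* if
$$\|\kappa\|_{H^{1/2}}\le K,\qquad |s-s'|\le K\operatorname{dist}_\Sigma(z(s),z(s')).$$
For $\varphi\in H^{1/2}$, let $\psi\in\dot H^1(\Sigma)$ solve

$$\int_\Sigma\mu\nabla\psi\cdot\nabla\zeta=\int_\Gamma\varphi\,\partial_s\zeta\,ds\qquad\text{for all }\zeta\in\dot H^1(\Sigma).\tag{2.1}$$

Then $u=(-\partial_2\psi,\partial_1\psi)$ is the finite energy solution of (1.1) with $P_+-P_-=\varphi$. We define
$$\Lambda\varphi=\partial_s\psi=u\cdot\nu .$$
The operator $\Lambda$ is symmetric, and $\langle\Lambda\varphi,\varphi\rangle=\int\mu|u|^2$. For $\mu_-=0$ it is the Dirichlet–Neumann operator. The system (1.1)–(1.2) becomes

$$V=\Lambda(\kappa+\mathsf gx_2).\tag{2.2}$$

For $h$ small in $H^3$, we solve (2.1) for the curve $z+h\nu$, with $\varphi$ regarded as a function of $s$, and put $\Lambda^h\varphi=\partial_s[\psi(z+h\nu)]$. The derivative of $h\mapsto\Lambda^h$ at $0$ is denoted by $\Lambda'[h]$. The properties of these operators are proved in Propositions 7.1–7.3. In particular, $\Lambda-|D|$ is of order at most $1/2$.

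## 3. Main results

When $\mathsf g=0$, the family $t^{1/3}\Gamma$ solves (2.2) exactly when

$$\Lambda\kappa=\tfrac13\,z\cdot\nu .\tag{3.1}$$

**Definition 3.1.** A *profile* of angle $\theta=\pi-2\alpha\in(0,2\pi)$ is an unbounded curve with the following properties. It is $K$-regular for some $K$ and solves (3.1). Together with its filling it is symmetric, with $z(-s)=-\overline{z(s)}$ and $\vartheta(0)=0$. Finally, $\kappa,s\kappa\in H^\infty$ and $\int\kappa\,ds=2\alpha$.

We will see that a profile is asymptotic to the boundary of a wedge of opening $\theta$ with vertex at the origin. We put $\ell=\frac32\int\mu|u|^2$. This number is positive unless the profile is a line.

A *curvilinear polygon* is a Jordan curve made of finitely many arcs, each smooth up to its endpoints, which meet at vertices $x_j$ with angles $\theta_j\in(0,2\pi)$. The angles are measured in $\Omega_+$, which may be either the interior or the exterior.

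**Theorem 3.2.** *Let $\mu_+>0$, $\mu_-\ge0$ and $\mathsf g\in\mathbb R$, and let $\Gamma_0$ be any curvilinear polygon. There exist $T>0$ and a smooth family of smooth closed curves $\Gamma(t)$, $0<t\le T$, that solves (1.1)–(1.2) and has the following properties.*

1. *The Hausdorff distance from $\Gamma(t)$ to $\Gamma_0$ is $O(t^{1/3})$. Away from the vertices, $\Gamma(t)\to\Gamma_0$ in $C^1$.*
2. *The curvature of $\Gamma(t)$ is $O(t^{-1/3})$.*
3. *As $t\to0$, the curve $t^{-1/3}(\Gamma(t)-x_j)$ converges in $C^2_{\rm loc}$ to a rotation of a profile $\Gamma_j$ of angle $\theta_j$. These profiles can be prescribed arbitrarily.*
4. *The length of $\Gamma(t)$ is $|\Gamma_0|-\big(2\sum_j\ell_j+o(1)\big)t^{1/3}$.*

*If $\mu_->0$, then $\Gamma(t)$ is embedded. If $\mu_-=0$, it is embedded whenever the $\Gamma_j$ are, and any overlap lies within $O(t^{1/3})$ of the vertices.*

The profiles are supplied by the next result.

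**Theorem 3.3.** *For all $\mu_+>0$, $\mu_-\ge0$ and $\theta\in(0,2\pi)$, there is a profile of angle $\theta$. It can be taken embedded if $\mu_->0$, or if $|\theta-\pi|$ is small.*

We do not prove uniqueness. We also leave open whether the one-phase profiles are embedded for every angle.

## 4. Equation for Self-Similarity

### 4.1. Derivation of the main equation

Write $z=(q+ip)\tau$, so that $q=z\cdot\tau$ and $p=z\cdot\nu$. Then

$$q_s=1+\kappa p,\qquad p_s=-\kappa q.\tag{4.1}$$

For a profile, $p=3\Lambda\kappa$ and $q(0)=0$. Hence

$$|D|\kappa_s+\frac s3\kappa=F(\Gamma):=-\partial_s(\Lambda-|D|)\kappa-\kappa\int_0^s\kappa\Lambda\kappa,\qquad\int\kappa=2\alpha.\tag{4.2}$$

Conversely, suppose a symmetric curve satisfies (4.2). Define $p=3\Lambda\kappa$ and $q=s+\int_0^s\kappa p$. Then (4.1) holds, so $(q+ip)\tau$ has derivative $\tau$. It is therefore a vertical translate of $z$, and it solves (3.1).

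For odd $F$, the linear problem $|D|k_s+sk/3=F$, $\int k=2\alpha$, has the even solution $k=\mathcal S(\alpha,F)$ given by
$$\hat k(\xi)=2\alpha e^{-|\xi|^3}-3i\int_0^\xi e^{|\xi'|^3-|\xi|^3}\hat F(\xi')\,d\xi',$$
where $\hat k(\xi)=\int e^{-is\xi}k\,ds$. The first term is the linear profile of [2, 13]. Since $\xi^3-\xi'^3\ge\xi^2(\xi-\xi')$ for $0\le\xi'\le\xi$, Schur's test and the equation give

$$\|k\|_{H^{m+2}}+\|sk\|_{H^m}\lesssim_m|\alpha|+\|F\|_{H^m},\qquad m\in\mathbb R.\tag{4.3}$$

By Proposition 7.1, for $K$-regular curves and $m\ge3/2$,

$$\|F(\Gamma)\|_{H^{m-3/2}}\le C(K,\|\kappa\|_{H^m}).\tag{4.4}$$

Thus a solution of $\kappa=\mathcal S(\alpha,F(\Gamma))$ in $H^{3/2}$ gains half a derivative repeatedly, and it gives a profile.

### 4.2. A priori estimates

**Proposition 4.1.** *Let $\alpha_0<\pi/2$. There is $K$, depending only on $\alpha_0$ and $\mu_\pm$, such that every profile with $|\alpha|\le\alpha_0$ is $K$-regular and satisfies $\|\kappa\|_{H^2}+\|s\kappa\|_{L^2}\le K$. The only profile with $\alpha=0$ is the horizontal axis.*

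*Proof.* Implicit constants depend only on $\alpha_0$ and $\mu_\pm$. By symmetry we mostly consider $s\ge0$. Let $u,P,\psi$ correspond to $\varphi=\kappa$. By elliptic regularity they are smooth up to $\Gamma$ in each phase, and $u\to0$ at infinity. In particular $P=o(|x|)$.

The field $w=x/3-u$ has divergence $2/3$ and, by (3.1), is tangent to $\Gamma$. So if $U\subset\Sigma$ is bounded and $f$ is Lipschitz and vanishes on $\partial U\setminus\Gamma$, then

$$\int_Uw\cdot\nabla f=-\frac23\int_Uf.\tag{4.5}$$

We write $u_r=u\cdot x/|x|$.

**Step 1: the dissipation.** Let $E=\int\mu|u|^2=\int\kappa\Lambda\kappa$. As $s\to\infty$, we have $p\to0$ and
$$q-s=3\int_0^s\kappa\Lambda\kappa\to\ell=\tfrac32E.$$
Hence $|z|-s\to\ell$ and $\arg z\to\alpha$. Since $|z|_s\le1$,

$$e(s):=|z(s)|-s-\ell=\int_s^\infty(1-|z|_s)\,ds'\ge0.\tag{4.6}$$

If $\alpha=0$, then $\vartheta=o(s^{-1/2})$, so $s\ge\operatorname{Re}z=q\cos\vartheta-p\sin\vartheta=s+\ell+o(1)$. Thus $E=0$ and $\kappa=0$. This proves the last assertion.

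Let $d=\min|z|$, so that $\ell\le d$. Let $A(R)=R^{-2}|\Omega_+\cap\{|x|<R\}|$, which tends to $\theta/2$. The divergence theorem for $w$ gives
$$\tfrac13R^3A'(R)=\int_{\Omega_+\cap\{|x|=R\}}u_r .$$
Integrating and using the Cauchy–Schwarz inequality,
$$|A(R)-\theta/2|\lesssim R^{-2}\Big(E\sup_{R'\ge R}A(R')\Big)^{1/2}.$$
If $R^4\ge CE$ with $C$ large, this first bounds the supremum and then shows that $A(R)\notin\pi\mathbb Z$. So $\Gamma$ meets $\{|x|<R\}$, and therefore $d^4\lesssim E\lesssim d$. The nearest point of $\Gamma$ has $|s|\le d$ by (4.6), so $|z(0)|\le2d$. We conclude that

$$E\lesssim1,\qquad e(0)\lesssim1,\qquad |s|\le|z(s)|\le|s|+C.\tag{4.7}$$

**Step 2: the pressure on the axis.** We have $|\partial_s\arg z|=|p|/|z|^2$ and $(p/|z|)^2\le2(1-|z|_s)$. Hence

$$|\arg z(s)-\alpha|\le(2e(s)/s)^{1/2}.\tag{4.8}$$

So there are $c>0$ and $R_0\lesssim1$ such that $\Gamma$ avoids the sectors $\{|x_1|\le c|x_2|,\ \pm x_2\ge R_0/2\}$. These lie in $\Omega_\pm$, on a single sheet. If $\mu_-=0$, nothing lies over the lower one. Since $u$ is harmonic, $|\nabla P|\lesssim1/|x|$ in slightly smaller sectors.

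Put $k_\pm(R)=P_\pm(\pm iR)$ and normalize $k_-(R_0)=0$. For a compactly supported vector field $Y$,
$$\int_\Sigma\big(\mu u\cdot Y-P\,\nabla\cdot Y\big)=\int_\Gamma\kappa\nu\cdot Y=-\int_\Gamma\tau\cdot\partial_sY .$$
Take $Y=(0,f(x_1/R)\chi(x_2/R))$, where $f$ has integral $1$ and is supported in $[-c/2,c/2]$. The pressure term equals $R(k_+-k_-)+O(R)$, and the other terms are $O(R)$. Thus

$$|k_+(R)-k_-(R)|\lesssim1,\qquad|k_\pm(R)|\lesssim\log(2+R)\qquad(R\ge R_0).\tag{4.9}$$

**Step 3: uniform decay of $e$.** Call $R\ge R_0$ *good* if $|z|_s>0$ at every $s>0$ with $|z(s)|=R$. There is then exactly one such $s$, denoted $s_R$. The radii in $[R,\infty)$ that are not good are values of $|z|$ on the set $\{|z|_s\le0\}$. Their measure is therefore at most $e(R-C)$.

A good circle meets each phase in a single arc. On that arc,
$$|P-k_\pm(R)|\lesssim I(R):=\int_{|x|=R}|u| .$$
Integration by parts gives
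$$\int_{|x|<R}\mu|u|^2=\tfrac23\big(q(s_R)-s_R\big)-\int_{|x|=R}Pu_r .$$
Subtract this from $E=2\ell/3$ and use $q=|z||z|_s$. We obtain
$$\int_{|x|>R}\mu|u|^2+\tfrac23e(s_R)=\tfrac23R\big(1-|z|_s(s_R)\big)+\int_{|x|=R}Pu_r .$$
In the last integral we may replace $P$ by $P-k_-(R)$, because either the net flux vanishes or $k_-=0$. By (4.9), $e(s_R)\lesssim Q+Q^{1/2}$, where
$$Q(R)=R\big(1-|z|_s(s_R)\big)+I(R)^2 .$$
By (4.7), the integral of $Q\,dR/R$ over the good radii is $O(1)$. So for large $R_1$, some good $R\le R_1$ has $Q(R)\lesssim1/\log R_1$. Since $e$ is nonincreasing, $e(s)\to0$ uniformly over all the profiles considered.

**Step 4: the pressure.** Let $\epsilon>0$ be small. We claim that

$$|P|\le C_\epsilon+\epsilon|x|.\tag{4.10}$$

By Step 3, (4.9) and Chebyshev's inequality, there is $R_\epsilon$ with the following property. Every interval of length $\epsilon$ in $[R_\epsilon,\infty)$ contains a good radius $R$ such that $|P|\le C_\epsilon\sqrt R$ on $\{|x|=R\}$. We call these circles *barriers*.

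In a phase $\Omega$ of viscosity $\mu>0$, put
$$\Phi=P+\mu|x|^2/6,\qquad\text{so that }\nabla\Phi=\mu w.$$
Testing (4.5) with $(\Phi-c)_+$ gives a maximum principle: on a bounded subdomain of $\Omega$, the function $\Phi$ is at most its supremum over the part of the boundary that is not in $\Gamma$. Given $x$, we apply this inside a barrier of radius within $\epsilon$ of $\max(|x|,R_\epsilon)$. This proves the upper bound for $P$ in (4.10).

Next let $\mathcal A$ be the region between two barriers $R_-<R_+$, or inside one barrier $R_+$, with $R_-=0$. The multiplicity over $\mathcal A$ is at most

$$N\lesssim(1+R_+-R_-)(C_\epsilon+\epsilon R_+).\tag{4.11}$$

This needs proof only when $\mu_-=0$. In that case $\mathcal A$ is a topological disc, so the Gauss–Bonnet theorem gives $|\int_{\Gamma\cap\mathcal A}\kappa|\lesssim1$. Moreover $\kappa=P\le C_\epsilon+\epsilon R_+$ there. So the right side of (4.11) bounds the total absolute curvature of $\partial\mathcal A$, and hence its winding number about any point.

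For the lower bound, suppose that $P+\epsilon|x|$ has a negative minimum $-M$ over the closures of the phases, attained at $x_0\in\overline\Omega$. Put $R=|x_0|$ and $c_0=\Phi(x_0)$. Fix $R_*$ large in terms of $\epsilon$. There are two cases.

*Far case, $R>R_*$.* Let $\mathcal A$ lie between barriers in $(R-\epsilon,R)$ and $(R,R+\epsilon)$, and let $b=\epsilon R/8$. On $\mathcal A$ we have $\big||x|^2-R^2\big|/6\le\epsilon R/2$. So on these barriers,
$$\Phi\ge c_0+M+\epsilon R/2-C_\epsilon\sqrt{R+1}>c_0+b .$$

*Near case, $R\le R_*$.* Let $\mathcal A$ be the inside of a barrier in $(R_*,R_*+\epsilon)$, and let $b=1$. On the barrier, $\Phi\ge c_0+M-C_\epsilon$. We may assume that this exceeds $c_0+M/2+1$, since otherwise $M\le C_\epsilon$.

Let $U_c=\{x\in\Omega\cap\mathcal A:\Phi<c\}$ and $v(c)=|U_c|$. For $c\le c_0+b$, these sets stay away from the barriers. The pressure in the other phase is at least $-M-\epsilon|x|$. Hence on $\Gamma\cap\overline{U_{c_0+b}}$, the curvature towards $\Omega$ is at most
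$$P(x)-P(x_0)+\epsilon(|x|-R)\le B,$$
where $B=6b$ in the far case and $B=C_\epsilon$ in the near case. We now show that

$$v(c_0+b)\gtrsim\min(B^{-2},\,b/N).\tag{4.12}$$

Let $c<c_0+b$ be a regular value of $\Phi$ and of $\Phi|_\Gamma$. Let $U$ be a component of $U_c$, and let $\lambda$ be a level curve in $\partial U$. Either $\lambda$ is closed or both its ends lie on $\Gamma$. In both cases it cuts off a bounded part of $\Omega$, which is a topological half-plane. By the maximum principle, $\Phi<c$ in that part, so that part is $U$. Thus $U$ is bounded by $\lambda$ and at most one arc of $\Gamma$.

By Proposition 7.4, either $|U|\gtrsim B^{-2}$ or $|U|\lesssim N|\lambda|^2$. If the first alternative ever occurs, (4.12) follows. Otherwise $v(c)\lesssim NL(c)^2$, where $L(c)$ is the length of the level set. On the other hand,

$$\int_{\Phi=c}|\nabla\Phi|=\tfrac23\mu\,v(c),\tag{4.13}$$

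so the coarea formula and the Cauchy–Schwarz inequality give $L^2\le vv'$. Therefore $v'\gtrsim1/N$ almost everywhere on $(c_0,c_0+b)$, which proves (4.12).

In the far case $N\lesssim b$, so some regular value $c\le c_0+b$ has $v(c)\gtrsim(\epsilon R)^{-2}$. Integrate $w\cdot\nabla(|x|-R)$ by parts over $U_c$, using (4.13) and $\big||x|-R\big|\le\epsilon$. This shows that the mean of $u_r$ over $U_c$ is $R/3+O(1)$. Hence $E\gtrsim R^2v(c)\gtrsim\epsilon^{-2}$. For small $\epsilon$ this contradicts (4.7), so the far case does not occur.

In the near case, take $c=c_0+M/2+1$ and test (4.5) with $c-\Phi$. We get
$$C_\epsilon\ge\int_{U_c}|\nabla\Phi|^2=\tfrac23\mu\int_{U_c}(c-\Phi)\gtrsim M\,v(c_0+1).$$
By (4.12), $M\le C_\epsilon$. This proves (4.10).

**Step 5: the ends are graphs.** By (4.10), for $R$ large in terms of $\epsilon$ we have $|\kappa|\le B:=3\epsilon R$ on $[R-2,R+2]$. Put $g=1/(10B)$. We claim that
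$$|s-R|\le1,\quad\operatorname{dist}_\Sigma(z(s),z(s'))\le g\quad\Longrightarrow\quad|s-s'|<1/B .$$
By (4.6), (4.8) and Step 3, such an $s'$ satisfies $|s'-s|\le1$. If the claim fails, Proposition 7.5 gives a domain $U$ of diameter $O(1)$ containing a disc of radius $1/(3B)>3g$. Its boundary outside $\Gamma$ lies in a strip $\big||x|-R'\big|\le g$, with $R'=R+O(1)$.

Apply (4.5) with $f=(|x|-R'-g)_+$ and with $f=(R'-g-|x|)_+$. On each set $U\cap\{f>0\}$ the mean of $u_r$ is $R/3+O(1)$, and one of the two sets has area $\gtrsim B^{-2}$. So $E\gtrsim\epsilon^{-2}$, a contradiction.

Let $l=g/10$. By the claim, $\{z(s)+y\nu(s):R<s<R+l,\ 0<y<l\}$ is an embedded curvilinear square in $\Omega_+$. Suppose that $|p(R)|\ge|z(R)|/10$. The quantity $p/|z|=\sin(\arg z-\vartheta)$ changes by at most $1/50$ on $[R,R+l]$. So $\psi_s=p/3$ has a fixed sign and size at least $R/60$ there. The $\dot H^{1/2}$ trace inequality on the square gives $E\gtrsim(Rl)^2\gtrsim\epsilon^{-2}$, again a contradiction.

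We now fix $\epsilon$. We have found $R_1\lesssim1$ such that

$$|p|<|z|/10,\qquad|z|_s\ge0.99\qquad\text{for }s\ge R_1.\tag{4.14}$$

The sign of $|z|_s$ is determined by continuity from infinity.

**Step 6: there are no necks.** By (4.7), (4.8) and (4.14), there is $R_2\lesssim1$ such that $|z(s)-z(s')|\gtrsim|s-s'|$ unless $|s|,|s'|\le R_2$. On the remaining range, $|\kappa|\le B$ for a uniform constant $B$, and the same inequality holds when $|s-s'|\le1/B$.

Suppose that $|s-s'|\ge1/B$ and $\operatorname{dist}_\Sigma(z(s),z(s'))=g<1/(10B)$. Take $U$ from Proposition 7.5, and let $o$ be an endpoint of its mouth. Let $f$ be the logarithmic cutoff that is $0$ for $|x-x(o)|\le g$ and $1$ for $|x-x(o)|\ge1/(10B)$. The multiplicity is bounded by (4.11), so (4.5) gives
$$B^{-2}\lesssim\int_Uf\lesssim\|w\|_{L^2(U)}\|\nabla f\|_{L^2(U)}\lesssim|\log(10Bg)|^{-1/2}.$$
Thus $g\gtrsim1$, and $|s-s'|\lesssim\operatorname{dist}_\Sigma(z(s),z(s'))$ for all $s,s'$.

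**Step 7: Sobolev bounds.** We now know that, at a fixed small scale $c$, each phase is a Lipschitz domain near each point of $\Gamma$, with uniform constants. Since $\kappa=P_+-P_-$, the trace theorem gives
$$\iint_{|s-s'|<c}\frac{|\kappa(s)-\kappa(s')|^2}{|s-s'|^2}\,ds\,ds'\lesssim\int|\nabla P|^2\lesssim1.$$
By (4.7), $p/|z|$ is bounded in $L^2$. Hardy's inequality and (4.14) then bound $\vartheta-\alpha$ in $L^2(0,\infty)$. This bounds, in $\ell^2$, the averages of $\kappa=\vartheta_s$ against bump functions of width $c$. Hence $\|\kappa\|_{H^{1/2}}\lesssim1$, and $\Gamma$ is uniformly regular.

Proposition 7.1 with $k=1/2$ now gives
$$\|F\|_{H^{-1/2}}\lesssim\|\kappa\|_{H^1}+\|\kappa\|_{L^2}^2\|\Lambda\kappa\|_{L^2}\lesssim\|\kappa\|_{H^1}.$$
By (4.3) and interpolation, $\|\kappa\|_{H^{3/2}}\lesssim1+\|\kappa\|_{H^{3/2}}^{1/2}$. So $\|\kappa\|_{H^{3/2}}\lesssim1$. One more application of (4.4) and (4.3) completes the proof. ∎

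### 4.3. Existence of profiles

*Proof of Theorem 3.3.* Let $X$ be the space of even $\kappa\in H^2$ with $|s|^{3/4}\kappa\in L^2$. It embeds in $L^1$. By (4.3), the map $\mathcal S:\mathbb R\times H^{1/2}\to X$ is compact.

Let $\mathcal M$ be the set of symmetric curves with $z(0)=0$, $\vartheta(0)=0$, $\kappa\in X$ and $|\int\kappa|<\pi$ that are $K$-regular for some $K$. If $\mu_->0$, this is an open subset of $X$. If $\mu_-=0$, a curve may have several fillings, and we argue on a manifold.

Let $\Gamma\in\mathcal M$, and let $\|\kappa'-\kappa\|_X$ be small in terms of $K$ and $\pi-|\int\kappa|$. The function $z'-z$ on $\Gamma$ has Lipschitz constant $O(K\|\kappa'-\kappa\|_X)$ with respect to $\operatorname{dist}_\Sigma$. Extend it to a symmetric map $W$ on $\Sigma$ with a comparable constant. Then $x+W$ defines a filling of $z'$, or a homeomorphism of the plane if $\mu_->0$.

The result does not depend on the extension. Indeed, the linear homotopy between two extensions is constant on $\Gamma$ and lifts to an isotopy of $\Sigma$. These deformations are therefore the charts of a metrizable Banach manifold, and $\Gamma\mapsto\kappa$ is a local homeomorphism $\mathcal M\to X$.

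Pulling (2.1) back by $x+W$ changes its coefficients by $O(\|\kappa'-\kappa\|_X)$ in $L^\infty$. So $\Lambda:H^{1/2}\to H^{-1/2}$ depends continuously on $\Gamma$. By (4.4), $F(\Gamma)$ is locally bounded and weakly continuous in $H^{1/2}$. Hence $(\alpha,\Gamma)\mapsto\mathcal S(\alpha,F(\Gamma))\in X$ is continuous and locally compact.

On the open set where $\mathcal S(\alpha,F(\Gamma))$ is close to $\kappa$, let $H_\alpha(\Gamma)\in\mathcal M$ be the deformation of $\Gamma$ with curvature $\mathcal S(\alpha,F(\Gamma))$. Up to translation, the fixed points of $H_\alpha$ are exactly the profiles of angle $\pi-2\alpha$.

The fixed points with $|\alpha|\le\alpha_0$ form a compact set. By Proposition 4.1 and (4.3)–(4.4), any sequence of them has a subsequence whose curvatures converge in $X$. If $\mu_-=0$, deform the fillings to fillings of one fixed nearby curve with finitely many self-intersections. Such a curve has only finitely many fillings, since each is glued from a fixed finite collection of planar pieces with multiplicities given by the winding numbers. So a further subsequence converges in a single chart.

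We use the fixed point index on metrizable Banach manifolds [15]. For a continuous family of locally compact maps whose total set of fixed points is compact, the index is independent of the parameter, and a nonzero index gives a fixed point. At $\alpha=0$ the only fixed point is the line, so it remains to compute its index.

Suppose that $\kappa=\mathcal S(0,\lambda F(\Gamma))$ with $0\le\lambda\le1$. Then $\int\kappa=0$ and $s\kappa\in L^2$, so $\vartheta\in L^2$ by Hardy's inequality. Multiplying the equation by $\vartheta$ gives
$$\big\langle\big((1-\lambda)|D|+\lambda\Lambda\big)\kappa,\kappa\big\rangle+\frac16\int\vartheta^2+\frac\lambda2\int\vartheta^2\kappa\Lambda\kappa=0.$$
If $\|\kappa\|_X$ is small, this forces $\vartheta=0$. So the index of $H_0$ equals that of the zero map, which is $1$. Hence $H_\alpha$ has a fixed point for every $|\alpha|\le\alpha_0$, and $\alpha_0<\pi/2$ was arbitrary.

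For small $\alpha$, the same argument in a small ball of $X$ gives a fixed point in that ball. Such a curve is a graph. ∎

## 5. Linear Analysis

From now on, constants depend on $\Gamma_0$ and on the chosen profiles $\Gamma_j$. Objects attached to $\Gamma_j$ carry the index $j$, and $V_j=\Lambda_j\kappa_j$.

### 5.1. Locality and decay

**Lemma 5.1.** *Let $\Gamma$ be $K$-regular with $\kappa$ bounded in $H^\infty$, and suppose that it coincides with $\Gamma_j$ in $\{|x|<3R\}$. Let $h\in H^3(\Gamma)$ and $h_j\in H^3(\Gamma_j)$ agree there. If $\varphi$ is supported in $|s|\le2r$, with $1\le r\le R$, then*
$$\|\Lambda\varphi-\chi_R\Lambda_j\varphi\|_{H^{-1/2}}\lesssim(r/R)^\delta\|\varphi\|_{H^{1/2}},$$
$$\|\Lambda'[h]\varphi-\chi_R\Lambda_j'[h_j]\varphi\|_{H^{-1/2}}\lesssim(r/R)^\delta\big(\|h\|_{H^3}+\|h_j\|_{H^3}\big)\|\varphi\|_{H^{1/2}}.$$

*Proof.* We may assume that $R/r$ is large. For $Cr\le\varrho\le R$, the set $\{\varrho<|x|<2\varrho\}$ is an annulus or a uniformly Lipschitz annular sector, so the Poincaré inequality holds there.

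Let $J(\varrho)$ be the Dirichlet integral of $\psi$ outside $\{|x|<\varrho\}$. Test (2.1) with $\psi$ minus its mean on this annular set, times a cutoff that vanishes for $|x|<\varrho$. This gives $J(2\varrho)\le C(J(\varrho)-J(2\varrho))$. By iteration, $J(R/2)\lesssim(r/R)^{2\delta}\|\varphi\|^2_{H^{1/2}}$.

The same bound holds for $\psi_j$. The difference $\psi-\psi_j$ solves the homogeneous equation in $\{|x|<3R\}$. By Caccioppoli's inequality, its Dirichlet integral over $\{|x|<5R/2\}$ obeys the same bound. Taking traces proves the first estimate.

This argument uses only the ellipticity of the coefficients. It therefore applies to $\Lambda^{\lambda h}\varphi-\chi_R\Lambda_j^{\lambda h_j}\varphi$ when $h,h_j$ are small and $|\lambda|\le1$. By Proposition 7.3, this expression has a bounded second derivative in $\lambda$. Interpolation in $\lambda$ gives the second estimate, with $\delta/2$. ∎

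Split $\kappa_j=\chi_{\sqrt R}\kappa_j+O(R^{-1/2})$, and apply the lemma with $\Gamma=\Gamma_j$. Interpolating with the bounds in $H^\infty$, we get

$$\|\kappa_j\|_{H^m(|s|>R)}+\|V_j\|_{H^m(|s|>R)}\lesssim_mR^{-\delta}.\tag{5.1}$$

Each end of $\Gamma_j$ is the graph of a function $\eta(\rho)$ over a ray, where $\rho$ is the coordinate along the ray. We have $\eta/\rho\to0$ and $\eta-\rho\eta'=\pm3V_j(1+\eta'^2)^{1/2}$. Thus
$$\eta(\rho)=\rho\int_\rho^\infty\frac{\eta-\rho'\eta'}{\rho'^2}\,d\rho',$$
and Hardy's inequality with (5.1) gives

$$\|\eta\|_{H^m(\rho>R)}+\|\rho\eta'\|_{H^m(\rho>R)}\lesssim_mR^{-\delta}.\tag{5.2}$$

### 5.2. The approximate solution

By adding vertices of angle $\pi$, whose profiles are lines, we may assume that there are at least three vertices. Near $x_j$, choose coordinates in which the tangent wedge of $\Gamma_0$ is the asymptotic wedge of $\Gamma_j$. Each adjacent side is then the graph over a ray of a smooth function $\eta_0(\rho)=O(\rho^2)$.

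Let $R=t^{-1/12}$. Define $\Gamma^t$ by modifying $t^{-1/3}\Gamma_0$ near each vertex. We use the central part of $\Gamma_j$, with its filling, and continue it along each ray by the graph of
$$\chi_{4R}(\rho)\,\eta(\rho)+(1-\chi_{4R}(\rho))\,t^{-1/3}\eta_0(t^{1/3}\rho).$$
For small $t$, the curves $\Gamma^t$ are uniformly $K$-regular. They coincide with $\Gamma_j$ within distance $3R$ of the $j$th vertex.

From now on $z,\nu,\kappa,\Lambda$ refer to $\Gamma^t$, and $t^{-2/3}V$ denotes the normal velocity of $t^{1/3}\Gamma^t$. Let $I_j$ be the arc of $\Gamma^t$ that extends from the $j$th tip three quarters of the way to both neighboring tips. On $I_j$ we measure $s$ from the tip. Then

$$\|\kappa-\kappa_j\|_{H^m(I_j)}+\|V-V_j\|_{H^m(I_j)}\lesssim_mt^\delta.\tag{5.3}$$

Indeed, both differences vanish for $|s|\le2R$. Outside this range, the terms coming from the profile are controlled by (5.1)–(5.2). The curvature of the sides contributes $O(t^{1/6})$. The time derivative of the cutoff applied to $\eta_0$ contributes $O(t^{1/3}R^{5/2})=O(t^{1/8})$.

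We look for a solution $\Gamma(t)=t^{1/3}(z+h\nu)$. Let $t^{-2/3}\mathcal Dh$ be the time derivative of $t^{1/3}h$ along the normal trajectories of $t^{1/3}\Gamma^t$. On $I_j$,
$$\mathcal Dh=t\partial_th+\tfrac13h-\big(\tfrac s3+b\big)h_s,\qquad b=\int_0^s\kappa V .$$
Let $\kappa^h$ be the curvature of $z+h\nu$. Along normal trajectories, the rescaled time derivative of $\nu$ is $-V_s\tau$. Also $i\partial_s(z+h\nu)=(1-\kappa h)\nu-h_s\tau$. So (2.2) is equivalent to

$$(1-\kappa h)(V+\mathcal Dh)+hh_sV_s=\Lambda^h\big[\kappa^h+\mathsf g\,t^{2/3}(z+h\nu)_2\big].\tag{5.4}$$

To first order, $\kappa^h=\kappa+h_{ss}+\kappa^2h$. Dividing by $1-\kappa h$, we write (5.4) as

$$\mathcal Lh:=\mathcal Dh+|D|^3h-\mathcal Kh=f_0+\mathcal N(h).\tag{5.5}$$

Here
$$\mathcal Kh=(\Lambda-|D|)h_{ss}+\Lambda(\kappa^2h)+\Lambda'[h]\kappa+\kappa(\Lambda\kappa)h,\qquad f_0=\Lambda\kappa-V+\mathsf g\,t^{2/3}\Lambda z_2 .$$
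The remainder $\mathcal N$ consists of the nonlinear terms and the $h$-dependent part of the gravity term. By Propositions 7.1 and 7.3,

$$\mathcal K:H^{m+5/2}\to H^m\quad\text{is bounded uniformly in }t,\text{ for each }m\ge-3/2.\tag{5.6}$$

The same formulas define operators $\mathcal D_j,\mathcal K_j,\mathcal L_j$ on $\Gamma_j$.

Let $\tilde\chi_j$ be a fixed smooth function of the unscaled arclength $t^{1/3}s$. We take it supported in $I_j$ and equal to $1$ up to two thirds of the way to the neighboring tips.

**Proposition 5.2.**

1. *There is $\delta_0>0$ such that $\|f_0\|_{H^{3/2}}\lesssim t^{\delta_0}$.*
2. *$\mathcal K_j$ is compact from $H^{3/2}$ to $H^{-3/2}$ and from $H^{9/2}$ to $H^{3/2}$.*
3. *$\|\mathcal L\tilde\chi_j-\tilde\chi_j\mathcal L_j\|_{H^{9/2}\to H^{3/2}}\to0$ as $t\to0$.*

*Proof.* For $1\le r\le R$, (5.3) and $s\kappa_j\in H^\infty$ give, in every $H^m$,

$$\kappa=\sum_j\chi_r\kappa_j+O(r^{-1}+t^\delta).\tag{5.7}$$

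Take $r=\sqrt R$. Lemma 5.1, (5.1) and (5.3) show that
$$\Lambda\kappa=\sum_j\chi_RV_j+O(t^\delta)=V+O(t^\delta)\qquad\text{in }H^{-1/2}.$$
Both sides are bounded in $H^\infty$, so the same holds in every $H^m$. The gravity term is $O(t^{1/6})$. This proves (1).

Let $\omega_r$ be the sum of the cutoffs $\chi_r$ centered at the tips. We claim that for large $r\le R$,

$$\|\mathcal K(1-\omega_r)\|_{H^3\to H^{-1/2}}\lesssim r^{-\delta}+t^\delta.\tag{5.8}$$

For the first term of $\mathcal K$ this is Proposition 7.2. The second and fourth terms contain a factor $\kappa(1-\omega_r)$, which is small. For the third, use (5.7) with $\sqrt r$ in place of $r$, and apply Lemma 5.1 with $r/4$ in place of $R$ and $h_j=0$.

The same proof gives (5.8) for $\mathcal K_j$, without the term $t^\delta$. Interpolating with (5.6), we see that $\mathcal K(1-\omega_r)$ and $\mathcal K_j(1-\chi_r)$ are also small in the two norms of (2). Since $\mathcal K_j\chi_r$ is compact by Rellich's theorem and (5.6), assertion (2) follows.

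Now fix $r$, and let $h$ be supported in $|s|\le2r$ on $I_j$. We have
$$\|\mathcal Kh-\chi_R\mathcal K_jh\|_{H^{-1/2}}=o(1)\|h\|_{H^3}.$$
This follows term by term from Lemma 5.1, the decay of the kernel of $|D|$, and the proof of (1). In the term $\Lambda'[h]\kappa$ we use (5.7) with radius $\sqrt R$, and note that $h$ vanishes near the other tips. By (5.6), the convergence also holds from $H^{9/2}$ to $H^{3/2}$. By compactness, we may replace $\chi_R$ by $\tilde\chi_j$. Together with (5.8), this gives $\mathcal K\tilde\chi_j-\tilde\chi_j\mathcal K_j\to0$.

It remains to treat $\mathcal D$ and $|D|^3$. We have
$$\mathcal D(\tilde\chi_jh)-\tilde\chi_j\mathcal D_jh=-\tilde\chi_j(b-b_j)h_s-b(\partial_s\tilde\chi_j)h .$$
This tends to zero by (5.3) and $\partial_s\tilde\chi_j=O(t^{1/3})$. The commutator $[|D|^3,\tilde\chi_j]$ on the line is $O(t^{1/3})$. So is the error in passing from the line to the circle, because the kernel of $|D|^3$ decays like $s^{-4}$. ∎

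### 5.3. A right inverse

For $\beta>0$ and functions on $\Gamma^t$, $0<t\le T$, define
$$\|f\|_Z^2=\int_0^Tt^{-2\beta}\|f\|^2_{H^{3/2}}\frac{dt}t,\qquad\|h\|_Y^2=\int_0^Tt^{-2\beta}\big(\|h\|^2_{H^{9/2}}+\|\mathcal Dh\|_{H^{3/2}}^2\big)\frac{dt}t .$$
The trace theorem on the intervals $[t/2,t]$ gives

$$\|h(t)\|_{H^3}\lesssim t^\beta\|h\|_Y.\tag{5.9}$$

**Theorem 5.3.** *For all but finitely many $\beta>0$, and all sufficiently small $T$, the operator $\mathcal L:Y\to Z$ has a right inverse whose norm is bounded independently of $T$.*

*Proof.* We first treat $\mathcal L_j$ for $(s,t)\in\mathbb R\times(0,\infty)$. The change of variable $s\mapsto t^{1/3}s$ removes the term $s\partial_s$. By (5.6), what remains is $\partial_t+|D|^3$ plus lower order terms. So the equation $\mathcal L_jh=0$ is well posed in $L^2$ by the variational theory of parabolic equations.

Its solution operator from time $t'$ to time $t$ has the form $S(t/t')$, where $S$ is a strongly continuous multiplicative semigroup. A solution satisfies
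$$\tfrac12t\partial_t\|h\|_{L^2}^2+\tfrac12\|h\|_{L^2}^2+\||D|^{3/2}h\|_{L^2}^2=\big\langle(\mathcal K_j-\tfrac12\kappa_jV_j)h,h\big\rangle .$$
The operator on the right is compact from $H^{3/2}$ to $H^{-3/2}$. Hence, for some $r$ and $C$, the right side is at most
$$\tfrac14\big(\|h\|_{L^2}^2+\||D|^{3/2}h\|_{L^2}^2\big)+C\|h\|^2_{L^2(-r,r)} .$$
It follows that, for $t\ge1$,
$$\|S(t)h\|_{L^2}^2\le t^{-1/2}\|h\|_{L^2}^2+2C\int_1^t\|S(t')h\|^2_{L^2(-r,r)}\frac{dt'}{t'} .$$
By the Aubin–Lions lemma, the integral tends to zero along weakly null sequences $h$. So the essential norm of $S(e)$ is at most $e^{-1/4}$. In particular, its spectrum outside the open unit disc consists of finitely many eigenvalues of finite multiplicity.

Choose $\beta$ so that, for every $j$, none of these eigenvalues has modulus $e^\beta$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of that circle. The semigroup extends to a group on the finite-dimensional range of $\Pi_+$, and
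$$\|S(t)\Pi_-\|\lesssim t^{\beta-\delta}\quad(t\ge1),\qquad\|S(t)\Pi_+\|\lesssim t^{\beta+\delta}\quad(t\le1).$$
Define
$$\mathcal R_jf(t)=\int_0^tS(t/t')\Pi_-f(t')\frac{dt'}{t'}-\int_t^\infty S(t/t')\Pi_+f(t')\frac{dt'}{t'} .$$
Then $\mathcal L_j\mathcal R_jf=f$. By Young's inequality, $\mathcal R_j$ is bounded on $L^2(t^{-2\beta}dt/t;L^2)$.

The interior estimate for $\partial_t+|D|^3$, with the lower order terms handled by (5.6), reads
$$\int_t^{2t}\big(\|h\|_{H^{9/2}}^2+\|\mathcal D_jh\|^2_{H^{3/2}}\big)\frac{dt'}{t'}\lesssim\int_{t/2}^{2t}\big(\|\mathcal L_jh\|^2_{H^{3/2}}+\|h\|_{L^2}^2\big)\frac{dt'}{t'} .$$
Its constant is independent of $t$, by scaling. Summing over dyadic intervals, we find that $\mathcal R_j$ is bounded from $Z$ to $Y$ on the line.

Finally, let $\chi^j$ be a partition of unity on $\Gamma^t$ with bounded derivatives and $\tilde\chi_j\chi^j=\chi^j$. Extend $\chi^jf$ by zero in $s$ and $t$, and put $\mathcal R_0f=\sum_j\tilde\chi_j\mathcal R_j(\chi^jf)$. Then
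$$\mathcal L\mathcal R_0f=f+\sum_j(\mathcal L\tilde\chi_j-\tilde\chi_j\mathcal L_j)\mathcal R_j(\chi^jf).$$
By Proposition 5.2, the sum has norm $o(1)\|f\|_Z$ as $T\to0$. So $\mathcal R=\mathcal R_0(\mathcal L\mathcal R_0)^{-1}$ is the required right inverse. ∎

## 6. The Full Nonlinear Equation

*Proof of Theorem 3.2.* Choose profiles $\Gamma_j$, which exist by Theorem 3.3. Choose $\beta\in(0,\delta_0)$ as in Theorem 5.3.

The difference $\kappa^h-\kappa-h_{ss}-\kappa^2h$ has the form $c_1h_{ss}+c_2$. Here $c_1$ and $c_2$ are smooth functions of $(h,h_s)$ that vanish to first and second order respectively, with coefficients bounded in every $C^m$. We use
$$\|fg\|_{H^{5/2}}\lesssim\|f\|_{L^\infty}\|g\|_{H^{5/2}}+\|f\|_{H^{5/2}}\|g\|_{L^\infty}$$
together with Proposition 7.3. For $h,\tilde h$ small in $H^3$, we obtain
$$\begin{aligned}\|\mathcal N(h)-\mathcal N(\tilde h)\|_{H^{3/2}}\lesssim{}&\big(t^{1/6}+\|h\|_{H^3}+\|\tilde h\|_{H^3}\big)\|h-\tilde h\|_{H^{9/2}}\\&+\big(\|h\|_{H^{9/2}}+\|\tilde h\|_{H^{9/2}}\big)\|h-\tilde h\|_{H^3}.\end{aligned}$$
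By (5.9), $\mathcal N$ maps the unit ball of $Y$ into $Z$ with Lipschitz constant $O(T^{1/6}+T^\beta)$, and $\mathcal N(0)=0$. Moreover $\|f_0\|_Z\lesssim T^{\delta_0-\beta}$.

For small $T$, the map $h\mapsto\mathcal R(f_0+\mathcal N(h))$ is therefore a contraction of this ball. Its fixed point solves (5.5) and satisfies

$$\|h(t)\|_{H^3}\lesssim t^\beta.\tag{6.1}$$

We prove smoothness by Angenent's parameter argument [5]. Fix $t_0>0$, and parametrize the smooth family $\Gamma^t$, $t_0\le t\le2t_0$, by a variable $y$ on a fixed circle. For $(a_1,a_2)$ near $0$, consider
$$h\big(t+a_1(t-t_0),\ y+a_2(t-t_0)\big).$$
These functions have the same value at $t_0$. They solve equations that depend smoothly on $(a_1,a_2)$, because the reference curves are smooth and the proof of Proposition 7.3 applies to any small displacement.

By the estimate for $\mathcal N$, the linearization at $h$ is a small perturbation of $\mathcal L$. The initial value problem for $\mathcal L$ on $[t_0,2t_0]$ has maximal regularity in the spaces above, uniformly in $t_0$, by (5.6). The implicit function theorem shows that the shifted solutions depend smoothly on $(a_1,a_2)$. Hence $h$ is smooth for $t>t_0$. After decreasing $T$, we have a smooth solution on $(0,T]$.

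Properties (1)–(3) follow from (6.1), (5.2) and the definition of $\Gamma^t$. So do the assertions about embeddedness, since a $C^1$-small normal graph over a uniformly chord-arc curve is embedded.

For (4), the arc of $\Gamma_j$ from its tip to the coordinate $\rho$ has length $\rho-\ell_j+o(1)$, by (4.6) and (5.2). The interpolation with $\eta_0$ changes lengths by $o(1)$. Thus $|\Gamma^t|=t^{-1/3}|\Gamma_0|-2\sum_j\ell_j+o(1)$. Adding $h\nu$ changes the length by $O(\|h\|_{H^1})=o(1)$. ∎

## 7. Appendix

In this section, constants depend on $K$ and on the Sobolev norms of $\kappa$ named in each statement. If $\mu_-=0$, only the side $y>0$ of each collar is used.

**Proposition 7.1.** *Let $\Gamma$ be $K$-regular with $\kappa\in H^k$, $k\ge1/2$. For $0\le j\le k+1/2$,*
$$\|(\Lambda-|D|)\varphi\|_{H^{j-1/2}}\lesssim\|\varphi\|_{H^j}.$$
*If $\kappa\in H^\infty$, this holds for all real $j$.*

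*Proof.* Use the coordinates $\Xi(s,y)=z(s)+iy\,e^{-y^2D^2}\tau(s)$. The functions $\bar\tau\,\Xi_s-1$ and $\bar\tau\,\Xi_y-i$ have the form $\bar\tau\,n(yD)\tau$, with $|n(\xi)|\lesssim\min(1,|\xi|)$. So their $H^{k+1/2}$ norms are $O(|y|^{1/2})$. By the chord-arc condition, $\Xi$ is a diffeomorphism of a uniform collar into $\Sigma$. In these coordinates the Dirichlet form has a coefficient matrix $a$ with
$$\|a(\cdot,y)-I\|_{H^{k+1/2}}\lesssim|y|^{1/2}.$$

Let $y_1$ be small. Suppose that $\int\mu a\nabla\psi_1\cdot\nabla\zeta=\int G\cdot\nabla\zeta$ for all $\zeta\in\dot H^1(\Sigma)$, where $G$ is supported in $|y|\le y_1$. Then the tangential regularity estimate

$$\|\nabla\psi_1\|_{L^2(\Sigma)}+\|\nabla\psi_1\|_{L^2(|y|<y_1;H^j)}+\|\partial_s\psi_1|_\Gamma\|_{H^{j-1/2}}\lesssim\|G\|_{L^2_yH^j}\tag{7.1}$$

holds. For $a=I$, it follows from the energy and Caccioppoli inequalities and the trace theorem, because the equation commutes with Fourier multipliers in $s$. In general, $a-I$ is a small multiplier of $H^j$ on the collar, and the term $(a-I)\nabla\psi_1$ is absorbed.

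The flat problem has the stream function and pressure
$$\psi_0=-i\operatorname{sgn}(D)e^{-|y||D|}\varphi,\qquad P_0=\pm\mu_\pm e^{-|y||D|}\varphi\quad(\pm y>0).$$
They satisfy $\nabla^\perp P_0=\mu\nabla\psi_0$, where $\nabla^\perp=(-\partial_y,\partial_s)$. Also $\partial_s\psi_0=|D|\varphi$ at $y=0$.

Let $\omega$ be a cutoff supported in the collar and equal to $1$ on $\operatorname{supp}\varphi\times\{0\}$. Since $\omega P_0$ has jump $\varphi$, integration by parts gives $\int\varphi\,\partial_s\zeta=\int\nabla^\perp(\omega P_0)\cdot\nabla\zeta$. Therefore $\psi_1=\psi-\omega\psi_0$ solves the equation above with

$$G=\omega\mu(I-a)\nabla\psi_0+P_0\nabla^\perp\omega-\mu\psi_0\,a\nabla\omega.\tag{7.2}$$

Take $\omega=\omega(y)$. Since $\||y|^{1/2}\nabla\psi_0\|_{L^2_yH^j}\lesssim\|\varphi\|_{H^j}$, we have $\|G\|_{L^2_yH^j}\lesssim\|\varphi\|_{H^j}$. Now (7.1) gives the estimate. Negative $j$ follow by duality. ∎

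**Proposition 7.2.** *Let $\Gamma$ be $K$-regular and let $R$ be large. If $|\kappa|\le1/R$ within arclength $R$ of $\operatorname{supp}\varphi$, then*
$$\|(\Lambda-|D|)\varphi\|_{H^{-1/2}}\lesssim R^{-1/4}\|\varphi\|_{H^{1/2}}.$$

*Proof.* By the chord-arc condition, the normal coordinates $z+y\nu$ are valid for $|y|\le\sqrt R$ and $s$ within $3\sqrt R$ of the support. In this region $a-I=O(R^{-1/2})$.

Choose $\omega$ supported there, with $|\nabla\omega|\lesssim R^{-1/2}$, and with $\omega(s,0)=1$ within $\sqrt R$ of the support. The $L^2$ norms of $P_0$ and $\psi_0$ on $\{|y|<\sqrt R\}$ are $O(R^{1/4}\|\varphi\|_{L^2})$. So (7.2) gives $\|G\|_{L^2}\lesssim R^{-1/4}\|\varphi\|_{H^{1/2}}$. By the energy and trace inequalities, the same bound holds for $\|\partial_s\psi_1\|_{H^{-1/2}}$. Finally,
$$(\Lambda-|D|)\varphi-\partial_s\psi_1=\psi_0\,\partial_s\omega-(1-\omega)|D|\varphi .$$
This is $O(R^{-1/2}\|\varphi\|_{L^2})$ in $L^2$, because the kernel of $|D|$ is $O(s^{-2})$. ∎

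**Proposition 7.3.** *Let $\Gamma$ be $K$-regular with $\kappa\in H^\infty$. For $m=0$ and $m=2$, the map $h\mapsto\Lambda^h$ is analytic, with uniform bounds, from a ball of $H^3$ into the bounded operators $H^{m+1/2}\to H^{m-1/2}$. For $j\ge0$,*
$$\|\Lambda'[h]\varphi\|_{H^{j-1/2}}\lesssim\|h\|_{H^{j+1}}\|\varphi\|_{H^{j+2}}.$$

*Proof.* Pull (2.1) back by $z+(y+\omega(y)h)\nu$. The right side is unchanged. The matrix $a$ is replaced by a matrix $a^h$ that is analytic in $(h,h_s)$. The difference $a^h-a$ is supported in the collar and depends analytically on $h\in H^3$ with values in $L^\infty_yH^2$.

By the proof of Proposition 7.1, $\|\nabla\psi\|_{L^2_yH^m}\lesssim\|\varphi\|_{H^{m+1/2}}$ on the collar. The difference $\psi^h-\psi$ solves the equation in (7.1) with $G=-\mu(a^h-a)\nabla\psi^h$. A Neumann series gives the first assertion.

The derivative at $0$ corresponds to $G=-\mu a'[h]\nabla\psi$, where $a'[h]$ is linear in $(h,h_s)$. Since $H^j\cdot H^{j+1}\subset H^j$, (7.1) gives the second. ∎

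The next statement adapts the Pestov–Ionin argument; compare [1, 22].

**Proposition 7.4.** *Let $U\subset\Sigma$ be a Jordan domain bounded by a curve $\lambda$ and a smooth arc $\gamma$, which may be empty. Suppose that the curvature of $\gamma$ towards $U$ is at most $B$. Then either $x(U)$ has diameter at most $6|\lambda|$, or $U$ contains a disc of radius $1/(3B)$.*

*Proof.* Fix $o\in\lambda$, and let $\varrho$ be the maximum of $|x-x(o)|$ on $\overline U$. We may assume that $\varrho>3|\lambda|$. The maximum is then attained at an interior point $y_0$ of $\gamma$. The curvature there is at least $1/\varrho$, so $\varrho\ge1/B$.

For $y$ in the interior of $\gamma$, let $D_y$ be the largest disc in $U$ tangent at $y$. If $D_y$ touches $\partial U$ only at $y$, it is the osculating disc. Its radius is then at least $1/B$, and we are done. If $D_{y_0}$ touches $\lambda$, its diameter is at least $2\varrho/3$, and again we are done.

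In the remaining case we have a disc $D\subset U$ that touches $\gamma$ at two points $y_1,y_2$. Let $y$ be the midpoint of the arc between them, and let $y'\ne y$ be another contact point of $D_y$. We claim that $y'$ can be chosen on that arc.

Otherwise the chords $yy'$ and $y_1y_2$ cross in $U$. The set $D\cup D_y$ is star-shaped about the crossing point, so it lies on one sheet. Subtract the power function of $\partial D_y$ from that of $\partial D$. The result is affine, nonnegative on the first chord, and nonpositive on the second. It therefore vanishes on both, so $D_y=D$ and we may take $y'=y_1$.

Repeating this bisection, we obtain discs in $U$ that are tangent to $\gamma$ at pairs of points converging to a single point. Their radii converge to the radius of curvature at that point, which is at least $1/B$. ∎

**Proposition 7.5.** *Suppose that $|\kappa|\le B$ on $[a_0,b_0]$, that $b_0-a_0\ge1/B$, and that $\operatorname{dist}_\Sigma(z(a_0),z(b_0))\le g\le1/(10B)$. Then a subarc and a path of length at most $g$ (the mouth) bound a Jordan domain $U\subset\Sigma$ that contains a disc of radius $1/(3B)$.*

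*Proof.* Among the subintervals $[a,b]$ with $b-a\ge1/B$ and $\operatorname{dist}_\Sigma(z(a),z(b))\le g$, choose a shortest one. An arc of length between $1/B$ and $2/B$ has a chord of length at least $0.9/B$. Hence $b-a>2/B$.

A shortest path from $z(a)$ to $z(b)$ does not meet the open arc. Indeed, a meeting point would divide $[a,b]$ into two intervals, the longer of which would contradict minimality. So the path and the arc bound a Jordan domain, whose image has diameter at least $0.9/B>6g$. Proposition 7.4 applies. ∎
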